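\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,total={6in,9in}]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Sobolev maps with prescribed singularities\\ and $L^p$ forms with integer fluxes}
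\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every non-integer exponent $q$ and every closed simply connected manifold $N$, we determine which topological singularities occur for $W^{1,q}$ maps from a cube into $N$. We also compute, up to a multiplicative constant, the least energy needed to create them. The answer is expressed by $L^p$ differential forms with integer fluxes, together with an explicit term for torsion. In particular, for $1<p<1+1/k$, every $L^p$ $k$-form with integer fluxes differs by a closed form from the pull-back of the volume form by a map in $W^{1,kp}(Q,\s^k)$. This identifies the range of the distributional Jacobian above the critical exponent. The analogous statement holds for Hopf singularities. The same construction shows that the singularities of $W^{s,p}$ maps, for $0<s\le1$ and $sp$ not an integer, depend only on $sp$, and it bounds the Hopf invariant in the critical space $W^{s,n/s}$ for every $s\in(0,1)$.

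\medskip\noindent\textbf{MSC (2020)}: 58D15 (primary); 46E35, 55P62, 49Q15 (secondary).
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the results and motivation}

Let $Q=(0,1)^n$, let $2\le k<n$, and let $\omega$ be a volume form on $\s^k$ with integral one. If $u\in W^{1,q}(Q,\s^k)$ and $q\ge k$, then $u^*\omega$ belongs to $L^{q/k}$. Its integral over the boundary of almost every $(k+1)$-dimensional box is a degree, hence an integer. These integers are the \emph{topological singularities} of $u$, and the distributional Jacobian $d(u^*\omega)$ encodes them.

For $n=k+1$, Caniato and Gaia \cite{CG} study the class $\Omega^{n-1}_{p,\Z}$ of all $L^p$ forms with this integrality property, whether or not they come from a map. They also propose a class $\Omega_{p,H}$, in which the Hopf invariant replaces the degree. Both classes contain the pull-backs of Sobolev maps. We ask whether they contain any new singularities:
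\begin{quote}
\emph{Given a form with integer fluxes, is there a Sobolev map with the same singularities and comparable energy?}
\end{quote}
For the degree and the critical exponent $q=k$ the answer is yes \cite{BCL,ABO}. One joins the singularities by a connection and concentrates the map in a very thin tube around it. For $q>k$ the energy of a tube blows up as it gets thin. The tubes must then be thick, they compete for room, and they may have to do so at infinitely many scales.

We show that the answer is still yes, and that this is a general fact about simply connected targets. From now on $N$ is a closed simply connected submanifold of a Euclidean space and, unless stated otherwise,
\begin{equation}\label{eq:exp}
2\le k<q<k+1\le n,\qquad k\in\mathbb N,\qquad \Gamma:=\pi_k(N).
\end{equation}
There are no topological singularities for $q<2$ or $q\ge n$, so \eqref{eq:exp} covers all the relevant non-integer exponents.

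A \emph{box} is a subset of $Q$ which is a product of $k+1$ compact intervals and $n-k-1$ points, with its standard orientation. It is described by $n+k+1$ coordinates, and $dR$ denotes Lebesgue measure in these coordinates. A \emph{grid} is the cubical complex determined by finitely many values in $(0,1)$ on each axis. ``Almost every grid'' refers to Lebesgue measure on these values.

\begin{dfn}[Charges]
A \emph{charge} is a measurable function $T$ from boxes to $\Gamma$ with the following properties for almost every grid. The values of $T$ on the $(k+1)$-cells form a cellular cocycle, and its value on a box made of cells is the sum of its values on these cells.
\end{dfn}

A map $u\in W^{1,q}(Q,N)$ is continuous on the $k$-skeleton of almost every grid \cite{White,HangLin}. Its singularities are the charge
\[
\Sing(u)(R):=[u|_{\partial R}]\in\Gamma .
\]
For a map with finitely many singular points in dimension $k+1$, this is the sum of the homotopy classes of the singular points in $R$. The quantity we want to compute is
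\[
\mathbf E_q(T):=\inf\Big\{\int_Q|\nabla u|^q\ :\ u\in W^{1,q}(Q,N),\ \Sing(u)=T\Big\},\qquad\inf\emptyset:=+\infty .
\]

For a general target, the volume form is replaced by Sullivan's real minimal model \cite{Sullivan,GM}. Its generators of degree at most $k$ give finitely many smooth forms $\omega=(\omega_a)$ on $N$, of degrees $2\le|a|\le k$, with
\[
d\omega_a=P_a(\omega).
\]
Here $P_a$ is a polynomial in the generators of degree less than $|a|$.

\begin{dfn}[Formal maps]
A \emph{formal $W^{1,q}$ map} is a family $F=(F_a)$ of differential forms on $Q$, with $F_a$ of degree $|a|$ and of class $L^{q/|a|}$, such that $dF_a=P_a(F)$ in the sense of distributions whenever $|a|<k$.
\end{dfn}

A formal map has a \emph{flux} $\fl(F,\partial R)\in\Gamma\otimes\R$ through the boundary of almost every box, given by the integral formula \eqref{eq:flux} below. For $N=\s^k$, a formal map is an arbitrary $k$-form $F\in L^{q/k}$ and its flux is $\int_{\partial R}F$. For $N=\s^2$ and $k=3$, it is a pair made of a $2$-form $dA$ and a $3$-form $G$, and its flux is $\int_{\partial R}(A\wedge dA+G)$. We set
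\[
\mathbf F_q(T):=\inf\Big\{\sum_a\int_Q|F_a|^{q/|a|}\ :\ \fl(F,\partial R)=T(R)\otimes1\text{ for a.e. }R\Big\}.
\]
Forms do not see torsion. The group $\Gamma$ is finitely generated, so we can fix a projection $\tor$ of $\Gamma$ onto its torsion subgroup and set
\[
\mathbf Z_q(T):=\int_{\{R\,:\,\tor T(R)\neq0\}}\frac{dR}{(\diam R)^{q+k+1}} .
\]

\begin{thm}[Prescribed singularities]\label{thm:main}
There is a constant $C$ such that every charge $T$ satisfies
\[
C^{-1}\,\mathbf E_q(T)\le\mathbf F_q(T)+\mathbf Z_q(T)\le C\,\mathbf E_q(T).
\]
In particular, $T=\Sing(u)$ for some $u\in W^{1,q}(Q,N)$ if and only if $T\otimes1$ is the flux of a formal $W^{1,q}$ map and $\mathbf Z_q(T)<\infty$.
\end{thm}

No regularity is assumed on $T$, and its support may be dense. If $\Gamma$ is finite, the theorem says that $\mathbf E_q$ is comparable to the explicit integral $\mathbf Z_q$. For the degree and the Hopf invariant it answers the question above.

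\begin{cor}[Range of the Jacobian]\label{cor:degree}
Let $1<p<1+1/k$, and let $F\in L^p(Q)$ be a $k$-form with $\int_{\partial R}F\in\Z$ for almost every box. Then there is $u\in W^{1,kp}(Q,\s^k)$ with
\[
d(u^*\omega)=dF\qquad\text{and}\qquad\int_Q|\nabla u|^{kp}\le C\int_Q|F|^p .
\]
If $n=k+1$, the Jacobians $*d(u^*\omega)$ of the maps in $W^{1,kp}(Q,\s^k)$ are exactly the distributions
\[
T=\sum_i(\delta_{P_i}-\delta_{N_i})\quad\text{with}\quad\sum_i|P_i-N_i|<\infty\quad\text{and}\quad T\in W^{-1,p}(Q).
\]
The least energy of a map with Jacobian $T$ is comparable to $\|T\|_{W^{-1,p}}^p$.
\end{cor}

The last assertion is the counterpart, above the critical exponent, of the formula of Brezis, Coron and Lieb \cite{BCL}. In the next statement $H$ is the Hopf invariant. For $m$ even, its set of values on $\pi_{2m-1}(\s^m)$ is $\Z$ if $m=2,4,8$ and $2\Z$ otherwise.

\begin{cor}[Hopf singularities]\label{cor:hopf}
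Let $m$ be even, $k=2m-1<n$ and $2-1/m<p<2$. Let $A\in W^{1,p}(Q)$ be an $(m-1)$-form such that $\int_{\partial R}A\wedge dA$ is a value of $H$ for almost every box. Then there is $u\in W^{1,mp}(Q,\s^m)$ with
\[
H(u|_{\partial R})=\int_{\partial R}A\wedge dA\ \text{ for a.e. }R\qquad\text{and}\qquad\int_Q|\nabla u|^{mp}\le C\int_Q|dA|^p .
\]
\end{cor}

Our construction applies to fractional Sobolev maps as well. If $sp=q$, a map in $W^{s,p}(Q,N)$ is again continuous on the $k$-skeleton of almost every grid, so $\Sing(u)$ makes sense.

\begin{thm}[Fractional spaces]\label{thm:frac}
Let $0<s<1$ and $sp=q$. For every charge $T$, the infimum of $[u]^p_{W^{s,p}}$ over the maps $u\in W^{s,p}(Q,N)$ with $\Sing(u)=T$ is comparable to $\mathbf E_q(T)$, with constants independent of $T$.
\end{thm}

Finally, the construction gives information on homotopy classes in the conformally invariant case $q=n$. For $u:\s^n\to N$ consider the gap potential
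\[
I_\eps(u):=\iint_{\{|u(x)-u(y)|>\eps\}}\frac{dx\,dy}{|x-y|^{2n}} .
\]
It is at most $\eps^{-p}[u]^p_{W^{s,p}}$ whenever $0<s<1$ and $sp=n$.

\begin{thm}[Homotopy classes]\label{thm:critical}
Let $n\ge2$. There are $\eps>0$ and $C$, depending on $n$ and $N$, such that every continuous map $u:\s^n\to N$ is homotopic to a Lipschitz map $w$ with
\[
\int_{\s^n}|\nabla w|^n\le C\,I_\eps(u).
\]
\end{thm}

Hence every estimate of a homotopy invariant by the $n$-energy, such as those of \cite{HR2}, holds for all the critical fractional energies. Here is the basic example.

\begin{cor}\label{cor:hopfest}
Let $m$ be even and $n=2m-1$. For every continuous $u:\s^n\to\s^m$ and every $s\in(0,1)$,
\[
|H(u)|\le C\,I_\eps(u)^{\frac{n+1}n}\le C_s\,[u]_{W^{s,n/s}}^{\frac{n+1}s}.
\]
\end{cor}

\subsection{Related literature and open problems}

Topological singularities are the local obstruction to strong approximation by smooth maps \cite{Bethuel,HangLin}. The problem of prescribing them has mostly been studied at integer exponents. Alberti, Baldo and Orlandi \cite{ABO} found the range of the Jacobian on $W^{1,k}(Q,\s^k)$, and Bousquet and Mironescu \cite{BoM} found it on $W^{s,p}$ for $sp=k$. Other targets are treated by Pakzad and Rivi\`ere \cite{PR}, by Hardt and Rivi\`ere \cite{HR1,HR2}, and recently by Canevari and Orlandi \cite{CO}. The use of the minimal model to detect singularities is due to \cite{HR2}.

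Above the critical exponent, the range of the Jacobian is known for maps into the circle, where one can integrate a phase \cite{Bousquet,BrM}. To our knowledge it was not known for any sphere of dimension $k\ge2$.

The first inequality of Corollary \ref{cor:hopfest} answers a question of Van Schaftingen \cite{VS}. Schikorra and Van Schaftingen \cite{SV} proved the bound in $W^{s,n/s}$ for $s\ge n/(n+1)$. Park and Schikorra \cite{PS} treated other rational homotopy invariants for $s$ close to $1$.

The closest relative of Theorem \ref{thm:main} is the shadowing principle of Manin \cite{Manin}, which turns a \emph{bounded} formal map into a Lipschitz map. Lemma \ref{lem:cell} below is a version of his argument for a single cell. We also use the count of bad Whitney cubes from \cite{BBM,BBN}, the projection method of Hardt and Lin \cite{HL}, and random cubic decompositions as in \cite{White,HangLin,CG}. Decompositions of a half-space with a large ratio between consecutive scales appear in \cite{VS2}.

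The new step is Proposition \ref{prop:scales}. We build the map from large scales to small ones, and we erase and rebuild it wherever the data concentrate at a finer scale. Along with the map we carry a formal homotopy to the data. This homotopy consists of forms of degree at least two, so it becomes small when the scale is refined. For this reason the map need not be changed where the data do not concentrate, and errors do not accumulate.

Three questions remain open here. The first is to describe $\mathbf E_q$ for a general target when $q$ is an integer. The second is to extend Theorem \ref{thm:frac} to $s>1$. The third concerns Hopf singularities. By Corollary \ref{cor:degree}, the degree singularities of $W^{1,q}$ maps form a group. The description in Corollary \ref{cor:hopf} is quadratic, and we do not know whether Hopf singularities do.

\subsection{Organization of the paper}

Section 2 deals with formal maps on finite complexes and their realization by genuine maps. Section 3 contains the construction across scales (Section 3.1), the choice of the grids (Section 3.2) and the regularization of the forms (Section 3.3). Theorem \ref{thm:main} and its corollaries are proved in Sections 3.4 and 3.5. Section 4 contains the proofs of Theorems \ref{thm:frac} and \ref{thm:critical}. Two standard lemmata are proved in the appendix.

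\subsection{Notation}
\begin{itemize}
\item A \emph{complex} $K$ is a finite cell complex in a Euclidean space whose cells are convex polytopes, the boundary of each cell being a union of cells. Its $j$-skeleton is $K^{(j)}$. We write $I=[0,1]$.
\item The pointwise norm of a form is its comass.
\item If $\Pi\subset\R^n$ is a coordinate subspace, $M_\Pi$ is the Hardy--Littlewood maximal operator along the translates of $\Pi$. Functions on $Q$ are taken Borel and are extended by zero.
\item $[u]^p_{W^{s,p}}=\iint|u(x)-u(y)|^p|x-y|^{-n-sp}\,dx\,dy$.
\item We fix an exponent $r\in(k,q)$. Constants may depend on $n$, the exponents, $N$, and the choices of $\omega$ and $\tor$.
\end{itemize}

\section{Formal maps and their realizations}

In this section we also allow $k=n$, except where the exponent $r$ is involved.

\subsection{Forms on complexes}

Let $\B(K)$ be the algebra of Whitney's flat forms on a complex $K$, that is, bounded forms with bounded differential. We use the following standard properties \cite{Whitney}; see \cite{BeM} for their use in rational homotopy theory. The space $\B^j(K)$ is complete for the norm $\|\alpha\|_\infty+\|d\alpha\|_\infty$. Flat forms can be pulled back by Lipschitz maps, with $\|f^*\alpha\|_\infty\le\Lip(f)^j\|\alpha\|_\infty$. They can be glued along subcomplexes, they satisfy Stokes' formula, and they compute the real cohomology of complexes and of pairs.

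If $\dim K\le k$, let $\W^j(K)$ be the completion of $\B^j(K)$ for the norm
\[
\sum_{\text{cells }\tau\text{ of }K}\Big(\|\alpha\|_{L^{r/j}(\tau)}+\|d\alpha\|_{L^{r/(j+1)}(\tau)}\Big),\qquad r/0:=\infty .
\]
An element of $\W^j(K)$ is a family of forms, one on each cell. By H\"older's inequality, $\W(K)$ is a differential graded algebra with continuous product, and it contains $\B(K)$. The letter $\A$ stands for $\B$ or $\W$.

\begin{lem}\label{lem:poincare}
Let $\sigma$ be a cell of dimension $e$, with $e\le k$ if $\A=\W$. The restriction $\A(\sigma)\to\A(\partial\sigma)$ is onto. Its kernel $\A(\sigma,\partial\sigma)$ has cohomology only in degree $e$, and integration identifies this cohomology with $\R$.
\end{lem}

\begin{proof}
Let $\pi$ be the radial projection from the barycenter of $\sigma$ onto $\partial\sigma$. Let $\chi$ be a Lipschitz function which vanishes near the barycenter and equals $1$ on $\partial\sigma$. Then $\alpha\mapsto\chi\,\pi^*\alpha$ is a bounded extension operator for both norms.

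For $\B$ the second assertion is the de Rham theorem. For $\W$ it is clear in degree $0$. Let $\alpha\in\W^j(\sigma,\partial\sigma)$ be closed, with $1\le j\le e$, and with integral zero if $j=e$. By Stokes' formula, the extension of $\alpha$ by zero is closed in $\R^e$. Since $r/j>1$, the Bogovski\u\i\ operator for differential forms \cite{CM} gives $\beta\in W_0^{1,r/j}(\sigma)$ with $d\beta=\alpha$. Since $e<r$, the space $W_0^{1,r/j}(\sigma)$ embeds into $L^{r/(j-1)}(\sigma)$. So $\beta$ is a limit in $\W^{j-1}(\sigma)$ of smooth forms with compact support in the interior.
\end{proof}

By induction on the cells, the inclusion $\B(K)\subset\W(K)$ induces an isomorphism in cohomology. By the open mapping theorem, extensions and primitives can be chosen with linear bounds whenever they exist. All the cells to which we apply these bounds have finitely many shapes up to similarity.

\subsection{Fluxes}

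A \emph{formal map in $\A(K)$} is a family $\varphi=(\varphi_a)$ with $\varphi_a\in\A^{|a|}(K)$ and $d\varphi_a=P_a(\varphi)$ for all $a$. It is \emph{flat} if $\A=\B$, and then we write $\|\varphi\|_\infty=\max_a\|\varphi_a\|_\infty$.

Two formal maps are \emph{homotopic} if they are the values at $t=0$ and $t=1$ of a solution of the same equations in $\A(K)[t,dt]$, the algebra of forms which are polynomial in $t$. For $\beta=\beta'(t)+dt\wedge\beta''(t)$ we write $\int_0^t\beta=\int_0^t\beta''(t')\,dt'$, so that
\begin{equation}\label{eq:homotopy}
d\int_0^t\beta+\int_0^td\beta=\beta-\beta|_{t=0}.
\end{equation}

Suppose that $K$ is homotopy equivalent to a wedge of $j$-spheres, with $j\ge2$, and let $\varphi$ be a formal map in $\A(K)$. For $|a|<j$ define, by induction on the degree,
\[
\Phi_a:=\int_0^tP_a(\Phi)+d(t\,c_a),\qquad\text{where}\qquad dc_a=\varphi_a-\int_0^1P_a(\Phi).
\]
The last form is closed by \eqref{eq:homotopy}, so $c_a$ exists. Thus $\Phi$ is a homotopy from $0$ to $\varphi$ in the degrees below $j$. Put $V_j:=\R^{\{a\,:\,|a|=j\}}$, so that $V_j=0$ unless $2\le j\le k$. The \emph{flux} of $\varphi$ is
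\begin{equation}\label{eq:flux}
\fl(\varphi):=\Big[\varphi_a-\int_0^1P_a(\Phi)\Big]_{|a|=j}\in H^j(K;V_j).
\end{equation}
If $K$ is an oriented sphere, we integrate and regard the flux as an element of $V_j$. We need two classical facts of rational homotopy theory \cite{Sullivan,GM}; see also \cite{HR2,Manin}.
\begin{itemize}
\item[(S1)] The flux does not depend on the choice of the primitives $c_a$. Two formal maps in $\A(K)$ are homotopic if and only if they have the same flux.
\item[(S2)] For $2\le j\le k$, the assignment $[f]\mapsto\fl(f^*\omega)$ induces an isomorphism $\pi_j(N)\otimes\R\to V_j$.
\end{itemize}
Fact (S1) is obstruction theory for minimal algebras. It holds for every commutative differential graded algebra whose reduced cohomology is concentrated in degree $j$. It implies that the flux commutes with pull-backs. By (S2), we identify $\Gamma\otimes\R$ with $V_k$.

The open mapping theorem allows us to choose the $c_a$ with linear bounds, and to choose them convergent along a convergent sequence of formal maps. Hence the flux is continuous in $\varphi$ and bounded on bounded sets.

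Let now $F$ be a formal $W^{1,q}$ map. The mollifications of $F_a$ converge locally in $L^{q/|a|}$. For $|a|<k$, their differentials converge locally to $P_a(F)$ in $L^{q/(|a|+1)}$. By Fubini's theorem, $F$ restricts to a formal map in $\W(\G^{(k)})$ for almost every grid $\G$; the equations with $|a|=k$ are void on a $k$-dimensional complex. This defines $\fl(F,\partial R)$ for almost every box.

\begin{lem}[Extension of formal maps]\label{lem:extension}
A flat formal map $\varphi$ on the boundary of a cell $\sigma$ extends to a flat formal map $\psi$ on $\sigma$ if and only if its flux vanishes. One can then achieve $\|\psi\|_\infty\le\mu(\|\varphi\|_\infty)$, where $\mu$ is a polynomial depending on $\sigma$ with $\mu(0)=0$.
\end{lem}

\begin{proof}
Let $\dim\sigma=j+1$. If $j\le1$, then $\varphi=0$, the flux is zero by convention, and we take $\psi=0$. Let $j\ge2$, and suppose that $\psi$ has been constructed in the degrees below $|a|$. Extend $\varphi_a$ to a flat form $\tilde\varphi_a$. The form $P_a(\psi)-d\tilde\varphi_a$ is closed and lies in $\B(\sigma,\partial\sigma)$. If it has a primitive $\beta\in\B(\sigma,\partial\sigma)$, we set $\psi_a=\tilde\varphi_a+\beta$.

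By Lemma \ref{lem:poincare}, the only obstruction arises for $|a|=j$, and it equals $\int_{\partial\sigma}\varphi_a-\int_\sigma P_a(\psi)$. Since $\sigma$ is contractible, the homotopy $\Phi$ in \eqref{eq:flux} can be constructed for $\psi$ on all of $\sigma$. Then $d\int_0^1P_a(\Phi)=P_a(\psi)$, and by Stokes' formula the obstruction is the component $a$ of the flux. The bound follows by induction on the degree.
\end{proof}

\subsection{Realizations}

It is convenient to enlarge the target. Triangulate $N$ and attach cells of dimension at least $k+2$ so as to kill $\pi_j$ for $k<j\le n$. Finitely many cells suffice, because simply connected finite complexes have finitely generated homotopy groups. We obtain a finite simplicial complex $U\supset N$ with
\[
\pi_j(U)=\pi_j(N)\ \text{ for }j\le k,\qquad\pi_j(U)=0\ \text{ for }k<j\le n .
\]
If $k=n$, then $U=N$.

The formal map $\omega$ extends to a flat formal map on $U$, still denoted by $\omega$. Indeed, $N\cup U^{(k+1)}$ retracts onto $N$ by a Lipschitz map, and Lemma \ref{lem:extension} gives no obstruction on the remaining simplices.

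\begin{dfn}
Let $\varphi$ be a flat formal map on $K$. A \emph{realization} of $\varphi$ is a pair $(f,\Phi)$, where $f:K\to U$ is Lipschitz and $\Phi$ is a flat formal map on $K\times I$ which equals $f^*\omega$ on $K\times\{0\}$ and $\varphi$ on $K\times\{1\}$. A \emph{deformation} of realizations of $\varphi$ is a realization of the pull-back of $\varphi$ to $K\times I$. The \emph{size} of $(f,\Phi)$ on a cube $\sigma$ is the larger of $\Lip(f|_\sigma)$ and $\|\Phi|_{\sigma\times I}\|_\infty$, computed after rescaling $\sigma$ to unit side.
\end{dfn}

\begin{lem}[Extension of deformations]\label{lem:hep}
Let $(f,\Phi)$ be a realization of $\varphi$ on $K$. Every deformation of its restriction to a subcomplex $K'$ extends to a deformation of $(f,\Phi)$.
\end{lem}

\begin{proof}
Let $L=(K\times\{0\})\cup(K'\times I)$. Extend the map from $L$ to $K\times I$ by a Lipschitz retraction. The formal part of the deformation is now prescribed on $(L\times I)\cup(K\times I\times\partial I)$. This set is a Lipschitz retract of $K\times I\times I$, and we pull back by the retraction.
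\end{proof}

We denote by $\Phi*\Phi'$ the concatenation of two flat formal maps on $K\times I$, each run at double speed.

\begin{lem}[Transport]\label{lem:transport}
Let $(f,\Phi)$ be a realization of $\varphi$ on $K$, and let $h:K'\times I\to K$ be Lipschitz. Then the realization $(f\circ h_1,h_1^*\Phi)$ of $h_1^*\varphi$ can be deformed to $(f\circ h_0,\ h_0^*\Phi*h^*\varphi)$.
\end{lem}

\begin{proof}
At time $\tau$ take $(f\circ h_\tau,\ h_\tau^*\Phi*(h^\tau)^*\varphi)$, where $h^\tau(x,t)=h(x,\tau+t(1-\tau))$. For $\tau=0$ this is the required realization. For $\tau=1$ it is $(f\circ h_1,h_1^*\Phi)$ reparametrized by $t\mapsto\min\{2t,1\}$. Interpolate linearly between this reparametrization and the identity.
\end{proof}

The next lemma follows the idea of \cite{Manin}.

\begin{lem}[Realization on one cube]\label{lem:cell}
For every $b\ge1$ there is $b'\ge b$ with the following property. Let $\sigma$ be a unit cube of dimension $j\le n$, and let $\varphi$ be a flat formal map on $\sigma$ with $\|\varphi\|_\infty\le1$. Let $(f,\Phi)$ be a realization of $\varphi$ of size at most $b$ on the proper faces of $\sigma$. Then $(f,\Phi)$ can be deformed, without change on $\partial\sigma$, to a realization of size at most $b'$.
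\end{lem}

\begin{proof}
For $j=0$ the size is zero. Let $j\ge1$. Below, ``bounded'' means bounded in terms of $b$.

\textbf{Step 1.} Null-homotopic maps $\partial\sigma\to U$ with bounded Lipschitz constant have extensions with bounded Lipschitz constant. Indeed, by the Arzel\`a--Ascoli theorem each of them is uniformly close to one of finitely many such maps, and $U$ is a Lipschitz retract of a neighborhood. Let $f_0$ be such an extension of $f|_{\partial\sigma}$, and let $\gamma\in\pi_j(U)$ be the difference class of $f$ and $f_0$.

The formal maps $f_0^*\omega$, $\Phi|_{\partial\sigma\times I}$ and $\varphi$ define a bounded formal map on the sphere $\partial(\sigma\times I)$. With $f$ in place of $f_0$ its flux would vanish, because $\Phi$ would extend it. So its flux is $\pm\gamma\otimes1$, and this vector is bounded. Hence $\gamma$ belongs to a finite set which depends only on $b$.

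Inserting into $f_0$ a fixed representative of $\gamma$, we obtain a map $f'$ with bounded Lipschitz constant which is homotopic to $f$ relative to $\partial\sigma$. With $f'$ in place of $f_0$ the flux vanishes. Lemma \ref{lem:extension} then gives a realization $(f',\Phi')$ of bounded size which agrees with $(f,\Phi)$ on $\partial\sigma$.

\textbf{Step 2.} Let $h$ be a Lipschitz homotopy from $f$ to $f'$ relative to $\partial\sigma$. The formal maps $h^*\omega$, $\varphi$, $\Phi$, $\Phi'$ and $\Phi|_{\partial\sigma\times I}$ define a formal map on $\partial(\sigma\times I\times I)$. Let $o\in V_{j+1}$ be its flux. If we modify $h$ by an element $\gamma'$ of $\pi_{j+1}(U)$, then $o$ changes by the flux of $\gamma'^*\omega$. By (S2), these fluxes form a cocompact lattice in $V_{j+1}$. So we can choose $h$ such that $o$ is bounded.

Fix a smooth $(j+1)$-form $\beta$ with compact support in the interior of $\sigma\times I$ and integral one. For $|a|=j+1$, add $\pm o_a\beta$ to $\Phi'_a$. The result is still a formal map, because the equations which involve $\Phi'_a$ have degree larger than $\dim(\sigma\times I)$. It has bounded size and the same boundary values. For the right sign, the flux $o$ becomes zero. Lemma \ref{lem:extension} now extends the formal map to $\sigma\times I\times I$, and this is the required deformation.
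\end{proof}

\section{Maps with prescribed singularities}

\subsection{Good cubes, bad cubes and the construction across scales}

Let $D$ be either $[0,1]^n$ or $\partial[0,1]^{n+1}$. Let $\Lambda\ge2$ be an integer and put $\ell_i=\Lambda^{-i}$. The \emph{cubes of level $i$} are the closed $n$-cubes of the standard subdivision of $D$ with side $\ell_i$. Their faces are the \emph{cells of level $i$}. The side of a cube $\kappa$ is denoted by $\ell(\kappa)$.

Given $J\ge2$, we make $X=D\times[\ell_J,1]$ into a complex. For each cell $\sigma$ of level $i$, it has a horizontal cell $\sigma\times\{\ell_i\}$ if $i\le J$, and a vertical cell $\hat\sigma=\sigma\times[\ell_{i+1},\ell_i]$ if $i<J$. Norms on these two cells are always computed after dilation by $1/\ell_i$.

Suppose that each cube of level $0,\dots,J-1$ has been declared \emph{good} or \emph{bad}. If $D=\partial[0,1]^{n+1}$, we require the cubes of level $0$ to be bad. Let $G_i$ be the union of the good cubes of level $i$. Let $Y\subset X$ be the union of the cells $\hat\kappa$ over all good cubes $\kappa$.

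\begin{prop}\label{prop:scales}
There is a choice of $\Lambda$, independent of $J$, for which the following holds. Let $\varphi$ be a flat formal map on $Y$ with $\|\varphi|_{\hat\kappa}\|_\infty\le1$ for every good cube $\kappa$, and let $(f,\Phi)$ be any realization of $\varphi$. Then there is a Lipschitz map $w:G_{J-1}\to U$, homotopic to $f(\cdot,\ell_J)$, such that for every $q\ge1$
\[
\int_{G_{J-1}}|\nabla w|^q\le C\sum_{\kappa\ \mathrm{bad}}\ell(\kappa)^{n-q}.
\]
The constant $C$ does not depend on $J$, on the labelling, or on $\varphi$, $f$ and $\Phi$.
\end{prop}

\begin{proof}
Starting from $b=1$, iterate $n+1$ times the passage from $b$ to $b'$ in Lemma \ref{lem:cell}. Let $B$ be the larger of the resulting number and $2(1+\sqrt n)^k$. It does not depend on $\Lambda$, so we may fix an integer $\Lambda\ge2B$.

Let $Y_i$ be the union of the cells $\hat\kappa$ over the good cubes of level at least $i$. For $i=0,\dots,J-1$ we construct a realization $(f_i,\Phi_i)$ of $\varphi$ on $Y_i$ such that
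\begin{enumerate}
\item $f_i$ is homotopic to $f|_{Y_i}$;
\item $(f_i,\Phi_i)$ has size at most $B$ on every cell of $G_i\times\{\ell_i\}$;
\item $f_0(\cdot,1)$ is constant on $G_0$, and $f_i(\cdot,\ell_i)=f_{i-1}(\cdot,\ell_{i-1})$ on $G_{i-1}\cap G_i$ for $i\ge1$.
\end{enumerate}

\textbf{Step 1: the first level.} If $G_0$ is empty, take $(f_0,\Phi_0)=(f,\Phi)$. Otherwise $G_0=[0,1]^n$, and we apply Lemma \ref{lem:transport} with $h(x,t)=(tx,1)$. The map $f\circ h_0$ is constant. Moreover $h_0^*\Phi=0$, because forms of degree at least two vanish on a segment. So the new realization on $G_0\times\{1\}$ has size at most $2(1+\sqrt n)^k$. Extend the deformation to $Y$ by Lemma \ref{lem:hep}.

\textbf{Step 2: the part which is kept.} Suppose that $(f_i,\Phi_i)$ is given, with $i<J-1$. Apply Lemma \ref{lem:transport} with
\[
h(x,t)=\big(x,(1-t)\ell_i+t\,\ell_{i+1}\big),\qquad x\in G_i\cap G_{i+1}.
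\]
This deforms the realization on $(G_i\cap G_{i+1})\times\{\ell_{i+1}\}$ to one whose map is $f_i(\cdot,\ell_i)$. When lengths are measured in units of $\ell_i$, this map is $B$-Lipschitz on each cell and the forms are bounded by $2B$.

Now measure lengths in units of $\ell_{i+1}$. The Lipschitz constant is divided by $\Lambda$. A form of degree $|a|$ on $\sigma\times I$ contains at least $|a|-1\ge1$ spatial differentials in each term, so its norm is divided by at least $\Lambda$. Therefore the size on the cells of level $i+1$ in $G_i\cap G_{i+1}$ is at most $2B/\Lambda\le1$. Extend the deformation to $Y_{i+1}$ by Lemma \ref{lem:hep}.

\textbf{Step 3: the part which is rebuilt.} Consider the remaining cells of $G_{i+1}\times\{\ell_{i+1}\}$, in order of increasing dimension. Each of them lies in $\hat\kappa$ for a good cube $\kappa$ of level $i+1$, so $\|\varphi\|_\infty\le1$ on it. Apply Lemma \ref{lem:cell} to each of them in turn. Each time, extend the deformation to $Y_{i+1}$ by Lemma \ref{lem:hep}, leaving unchanged the cells already treated. By the choice of $B$, the result $(f_{i+1},\Phi_{i+1})$ satisfies 1--3.

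\textbf{Step 4: the energy.} Let $w=f_{J-1}(\cdot,\ell_{J-1})$. By 1, it is homotopic to $f(\cdot,\ell_J)$. Consider a good cube of level $J-1$, and let $i$ be the least index such that the cubes of levels $i,\dots,J-1$ containing it are all good. By 3, we have $w=f_i(\cdot,\ell_i)$ on it. If $i=0$, then $w$ is constant there. If $i\ge1$, the cube lies in a bad cube $\kappa$ of level $i-1$, and $|\nabla w|\le C/\ell(\kappa)$ on it by 2. Thus
\[
|\nabla w|^q\le C\sum_{\kappa\ \mathrm{bad}}\ell(\kappa)^{-q}\,\mathbf 1_\kappa\qquad\text{a.e. in }G_{J-1},
\]
and we integrate.
\end{proof}

From now on $\Lambda$ is fixed, and constants may depend on it.

\subsection{Random cubic decompositions}

In the rest of Section 3, $D=[0,1]^n$. We map the finest subdivision of $D$ onto a random grid in $Q$. We fold it at the ends, so that $\partial Q$ needs no special treatment.

Let $M=\lfloor\Lambda^J/3\rfloor$. For $1\le j\le n$ and $0\le l\le M$, choose $x_{j,l}$ uniformly in the middle third of $[\frac l{M+1},\frac{l+1}{M+1}]$. Choose $y_j$ uniformly in $\{0,\dots,2M-1\}$. All these choices are independent. Let $\G$ be the grid with values $x_{j,l}$. Let $\theta_j:\R\to(0,1)$ be even, $2M$-periodic and affine between consecutive integers, with $\theta_j(l)=x_{j,l}$ for $0\le l\le M$. Define
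\[
\Theta:D\to Q,\qquad\Theta(z)=\big(\theta_j(\Lambda^Jz_j+y_j)\big)_{1\le j\le n}.
\]
We also regard $\Theta$ as a map on $X$ which is independent of the last variable. The following properties are immediate.
\begin{itemize}
\item $\Theta$ maps each cell of level $J$ affinely onto a cell of $\G$, with slopes of modulus between $1$ and $4$. It is at most $6^n$-to-one on $D$, and $\Theta(X^{(k)})\subset\G^{(k)}$.
\item There is a cube $\tilde Q\subset D$, made of cubes of level $J$, which $\Theta$ maps homeomorphically onto $\G$, increasingly in each variable.
\item For each vertex $z$ of level $J$, the random point $\Theta(z)$ has density at most $6^n$.
\end{itemize}
If $\sigma$ is a $(k+1)$-cell of any level, the chain $\Theta_\#\sigma$ is either zero or, up to sign, the box whose corners are the images of the corners of $\sigma$. So $T(\Theta_\#\sigma)$ is almost surely defined for every charge $T$.

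\begin{lem}[Counting bad cubes]\label{lem:count}
Let $0\le h\in L^q(Q)$, let $\eta>0$, and let $T$ be a charge. A cube $\kappa$ of level $i<J$ is called \emph{heavy} if $\ell_i\,h(\Theta(z))>\eta$ for some vertex $z\in\kappa$ of level $i+1$. It is called \emph{twisted} if $\tor T(\Theta_\#\sigma)\neq0$ for some $(k+1)$-cell $\sigma\subset\kappa$ of level $i+1$. Then
\[
\mathbb E\sum_{\kappa\ \mathrm{heavy}}\ell(\kappa)^{n-q}\le C\eta^{-q}\int_Qh^q,\qquad
\mathbb E\sum_{\kappa\ \mathrm{twisted}}\ell(\kappa)^{n-q}\le C\,\mathbf Z_q(T).
\]
\end{lem}

\begin{proof}
There are $\ell_i^{-n}$ cubes of level $i$, and each is heavy with probability at most $C|\{h>\eta/\ell_i\}|$. Moreover $\sum_i\ell_i^{-q}|\{h>\eta/\ell_i\}|\le C\eta^{-q}\int h^q$. This gives the first bound.

For the second, fix a $(k+1)$-cell $\sigma$ of level $i+1$. In each of its $k+1$ directions choose an auxiliary coordinate $c_j$, uniformly among the points of $(0,1)$ within distance $\ell_i$ of the corresponding coordinate of the image of a fixed corner of $\sigma$. For each corner $z$ of $\sigma$, let $R_z$ be the box parallel to $\sigma$ which has $\Theta(z)$ as a corner and the $c_j$ as its other endpoints. By additivity, $T(\Theta_\#\sigma)=\sum_z\pm T(R_z)$ almost surely.

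Each $R_z$ has diameter at most $C\ell_i$, and its law has density at most $C\ell_i^{-k-1}$ with respect to $dR$. So the second expectation is at most
\[
C\sum_i\ell_i^{-q-k-1}\,\big|\{R:\ \diam R\le C\ell_i,\ \tor T(R)\neq0\}\big|\le C\,\mathbf Z_q(T).\qedhere
\]
\end{proof}

\begin{lem}[Passage to the limit]\label{lem:limit}
Let $T$ be a charge and let $\mathcal E<\infty$. Suppose that for every $J$ and almost every $\Theta$ we are given a labelling of the cubes, measurable in $\Theta$, and $\varphi$, $f$, $\Phi$ as in Proposition \ref{prop:scales}, such that
\begin{enumerate}
\item $\mathbb E\sum_{\kappa\ \mathrm{bad}}\ell(\kappa)^{n-q}\le\mathcal E$;
\item for every box $\tilde R\subset\tilde Q$ made of cells of level $J$ with $\partial\tilde R\subset G_{J-1}$, the restriction of $f(\cdot,\ell_J)$ to $\partial\tilde R$ represents $T(\Theta(\tilde R))$.
\end{enumerate}
Then $\mathbf E_q(T)\le C\mathcal E$.
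\end{lem}

\begin{proof}
\textbf{Step 1: choice of $\Theta$.} Given a box $R$, let $R'$ be obtained by lowering each of its coordinates to the nearest value of the grid $\G$. For $J$ large, $R'$ is one of $2^{n+k+1}$ random boxes with prescribed indices $l$. Each of them lies within distance $C/M$ of $R$ and has density at most $CM^{n+k+1}$. Since $\Gamma$ is countable, almost every $R$ is a density point of $\{T=T(R)\}$. Hence $\mathbb P(T(R')\ne T(R))\to0$ for almost every $R$.

By dominated convergence and Markov's inequality, we can choose one $\Theta$ for each $J$ so that
\[
\sum_{\kappa\ \mathrm{bad}}\ell(\kappa)^{n-q}\le3\mathcal E\qquad\text{and}\qquad\big|\{R:\ T(R')\neq T(R)\}\big|\to0 .
\]
Boxes for which $R'$ is undefined or degenerate are included in the last set.

\textbf{Step 2: the maps.} Let $w$ be given by Proposition \ref{prop:scales}. Let $O_J\subset Q$ be the open set obtained from the interior of $\Theta(\tilde Q)$ by removing $\Theta(\kappa\cap\tilde Q)$ for all bad cubes $\kappa$ of level $J-1$. There are at most $C\mathcal E\ell_J^{q-n}$ such cubes. Their total volume is $O(\ell_J^q)$ and their total perimeter is $O(\ell_J^{q-1})$.

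Apply Lemma \ref{lem:projection} to $w\circ(\Theta|_{\tilde Q})^{-1}$. We obtain $u_J\in W^{1,q}(O_J,N)$ with $\int_{O_J}|\nabla u_J|^q\le C\mathcal E$. Extend $u_J$ to $Q$ by a constant in $N$. The extensions are bounded in $BV(Q)$, and the singular parts of their derivatives tend to zero on compact subsets. So a subsequence converges almost everywhere to a map $u\in W^{1,q}(Q,N)$ with $\int_Q|\nabla u|^q\le C\mathcal E$.

\textbf{Step 3: the singularities.} The boxes whose boundary comes within distance $C\ell_J$ of a given point have measure at most $C'\ell_J^{n-k}$. So the boxes whose boundary comes that close to a removed cube have measure $O(\ell_J^{q-k})$, which tends to zero.

For any other box $R$ in the interior of $\Theta(\tilde Q)$, moving the coordinates linearly deforms $\partial R$ to $\partial R'$ away from the removed cubes. By hypothesis 2 and Lemma \ref{lem:projection}, the map $u_J|_{\partial R}$ represents $T(R')$ for almost every such $R$.

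Pass to a subsequence along which the measures of all these exceptional sets are summable. Then, for almost every $R$, the map $u_J|_{\partial R}$ is Lipschitz and represents $T(R)$ for all large $J$. By Fubini's theorem and Fatou's lemma, we may also assume that $u_J\to u$ almost everywhere on $\partial R$ and that $\liminf_J\int_{\partial R}|\nabla u_J|^q<\infty$. Since $q>k$, a further subsequence converges to $u$ uniformly on $\partial R$. Hence $\Sing(u)(R)=T(R)$.
\end{proof}

\subsection{Smoothing on the $k$-skeleton}

\begin{lem}\label{lem:smoothing}
Every formal map $\psi$ in $\W(X^{(k)})$ is homotopic to a flat formal map $\varphi$ such that
\[
\|\varphi|_\sigma\|_\infty\le\mu\big(\|\psi\|_{\W(\sigma)}\big)\qquad\text{for every cell }\sigma\text{ of }X^{(k)}.
\]
Here $\mu$ is a polynomial with $\mu(0)=0$ which does not depend on $J$ or $\sigma$.
\end{lem}

\begin{proof}
\textbf{Step 1: a linear statement.} Let $\zeta\in\W^j(X^{(k)})$, with $j\ge2$, have flat differential. We claim that there is $c\in\W^{j-1}(X^{(k)})$ such that $\beta=\zeta+dc$ is flat and
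\[
\|c\|_{\W(\sigma)}+\|\beta\|_{\B(\sigma)}\le C\big(\|\zeta\|_{\W(\sigma)}+\|d\zeta\|_{\B(\sigma)}\big)\qquad\text{for every cell }\sigma .
\]
We proceed by induction on the dimension of the cells. Suppose that $c$ and $\beta$ are known on $\partial\sigma$, and extend them to $\tilde c\in\W(\sigma)$ and $\tilde\beta\in\B(\sigma)$. Then $\zeta+d\tilde c-\tilde\beta$ belongs to the Banach space
\[
Z=\{\xi\in\W^j(\sigma,\partial\sigma):\ d\xi\in\B^{j+1}(\sigma,\partial\sigma)\}.
\]
By Lemma \ref{lem:poincare}, the inclusion $\B(\sigma,\partial\sigma)\subset\W(\sigma,\partial\sigma)$ is an isomorphism in cohomology. Hence the continuous linear map
\[
\B^j(\sigma,\partial\sigma)\oplus\W^{j-1}(\sigma,\partial\sigma)\to Z,\qquad(\beta',c')\mapsto\beta'-dc',
\]
is onto. Write $\zeta+d\tilde c-\tilde\beta=\beta'-dc'$, with the bound given by the open mapping theorem. Then $c=\tilde c+c'$ and $\beta=\tilde\beta+\beta'$ are as claimed.

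\textbf{Step 2.} We construct a homotopy $\Psi$ from $\psi$ to $\varphi$ by induction on the degree. By \eqref{eq:homotopy}, the form $\zeta=\psi_a+\int_0^1P_a(\Psi)$ satisfies $d\zeta=P_a(\varphi)$, which is flat. Let $c$ be given by Step 1 and set
\[
\varphi_a=\zeta+dc,\qquad\Psi_a=\psi_a+\int_0^tP_a(\Psi)+d(tc).
\]
Then $d\Psi_a=P_a(\Psi)$, and $\Psi_a$ joins $\psi_a$ to $\varphi_a$. On each cell, the norms of $\varphi_a$ and of the coefficients of $\Psi_a$ are bounded by a polynomial without constant term in the norm of $\psi_a$ and the norms from the lower degrees.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textbf{From maps to forms.} Let $u\in W^{1,q}(Q,N)$ and $T=\Sing(u)$, and put $F_a=u^*\omega_a$. Then $|F_a|^{q/|a|}\le C|\nabla u|^q$. Extend the forms $\omega_a$ to a neighborhood of $N$ by the nearest point projection $\mathrm p_N$, cut them off, and let $u_\delta$ be mollifications of $u$. For $|a|<k$ we have $|a|+1<q$, so the identity $d(u_\delta^*\omega_a)=u_\delta^*d\omega_a$ passes to the limit. Thus $F$ is a formal $W^{1,q}$ map.

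Along a subsequence, for almost every box, $u_\delta\to u$ uniformly and in $W^{1,q}$ on every cell of $\partial R$. So $\mathrm p_N\circ u_\delta|_{\partial R}$ eventually represents $T(R)$, and $(\mathrm p_N\circ u_\delta)^*\omega\to F$ in $\W(\partial R)$. By continuity of the flux, $\fl(F,\partial R)=T(R)\otimes1$. Hence $\mathbf F_q(T)\le C\int|\nabla u|^q$.

Let $h$ be the function of Lemma \ref{lem:osc}, with $s=1$. A map with small oscillation on $\partial R$ is null-homotopic there. So, for almost every $R$ with $T(R)\neq0$, some corner $x$ satisfies $h(x)\diam R\ge c>0$. Parametrizing $R$ by this corner and its side lengths, we get
\[
\mathbf Z_q(T)\le C\int_Q\int_{\{z\in\R^{k+1}:\ |z|\ge c/h(x)\}}\frac{dz}{|z|^{q+k+1}}\,dx\le C\int_Qh^q\le C\int_Q|\nabla u|^q .
\]

\medskip\noindent\textbf{From forms to maps.} Let $F$ be a formal $W^{1,q}$ map with flux $T\otimes1$, and suppose that $\mathbf Z_q(T)<\infty$. Set
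\[
g=\sum_a|F_a|^{1/|a|},\qquad h=\max_{1\le\dim\Pi\le k}\big(M_\Pi(g^r)\big)^{1/r}.
\]
Since $r<q$, the maximal theorem gives $\int h^q\le C\int g^q$. Let $\eta>0$ be a small constant, fixed below. Declare a cube bad if it is heavy or twisted. By Lemma \ref{lem:count}, hypothesis 1 of Lemma \ref{lem:limit} holds with
\[
\mathcal E=C\eta^{-q}\sum_a\int_Q|F_a|^{q/|a|}+C\,\mathbf Z_q(T).
\]
It remains to construct $\varphi$, $f$ and $\Phi$ for almost every $\Theta$.

\textbf{Step 1: the $k$-skeleton.} The complexes $\G$ and $X$ are contractible, so their $k$-skeleta are homotopy equivalent to wedges of $k$-spheres. Since $T$ is a cocycle, $[\partial R]\mapsto T(R)$ defines a homomorphism $H_k(\G^{(k)})\to\Gamma$. Choose a Lipschitz map $f_\G:\G^{(k)}\to N$ which induces it. Then $f_\G^*\omega$ and $F$ have the same flux on $\G^{(k)}$.

On $X^{(k)}$ put $f=f_\G\circ\Theta$ and $\psi=\Theta^*F$. The map $f$ satisfies hypothesis 2 of Lemma \ref{lem:limit}. Moreover, $\psi$ is a formal map in $\W(X^{(k)})$, because $\Theta$ is a piecewise affine submersion of each cell onto a union of cells of $\G$.

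Let $\varphi$ be given by Lemma \ref{lem:smoothing}. The flat formal maps $f^*\omega$ and $\varphi$ have the same flux. By (S1) they are joined by a homotopy $\Phi$, which is in particular a flat formal map on $X^{(k)}\times I$. So $(f,\Phi)$ is a realization of $\varphi$ on $X^{(k)}$.

\textbf{Step 2: smallness over good cubes.} Let $\kappa$ be a good cube of level $i$. Let $\sigma\subset\kappa$ be a cell of level $i+1$ with $1\le\dim\sigma\le k$, and let $z$ be one of its vertices. The properties of $\Theta$ give
\[
\ell_i\Big(\fint_\sigma(g\circ\Theta)^r\Big)^{1/r}\le C\ell_i\,h(\Theta(z))\le C\eta .
\]
We have $|F_a|\le g^{|a|}$ and $|P_a(F)|\le Cg^{|a|+1}$. So, for $\eta\le1$, the rescaled $\W$-norm of $\psi$ on the $k$-skeleton of $\hat\kappa$ is at most $C\eta$. By Lemma \ref{lem:smoothing}, $\|\varphi\|_\infty\le C\eta$ there.

\textbf{Step 3: good cubes carry no charge.} Let $\tau$ be a $(k+1)$-cell of $X$ contained in $\hat\kappa$, and let $\gamma=[f|_{\partial\tau}]\in\Gamma$. If $\tau$ is vertical, then $\Theta_\#\partial\tau=0$, so $\gamma=0$. If $\tau$ is horizontal, then $\gamma=T(\Theta_\#\tau)$, and $\tor\gamma=0$ because $\kappa$ is not twisted. Moreover, $\gamma\otimes1$ is the flux of $\varphi$ on $\partial\tau$, which is at most $C\eta$. The image of $\Gamma$ in $V_k$ is discrete, so $\gamma\otimes1=0$ if $\eta$ is small. Hence $\gamma=0$.

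\textbf{Step 4: extension to $Y$.} Restrict $\varphi$, $f$ and $\Phi$ to $Y^{(k)}$. We extend them to the other cells $\tau$ of $Y$, in order of increasing dimension. The map $f$ extends with values in $U$: by Step 3 if $\dim\tau=k+1$, and by the choice of $U$ if $k+1<\dim\tau\le n+1$. The flux of $\varphi$ on $\partial\tau$ vanishes, so $\varphi$ extends by Lemma \ref{lem:extension}, with $\|\varphi\|_\infty\le C\eta$. Finally $\Phi$ extends by the same lemma, because $\partial(\tau\times I)$ is a sphere of dimension larger than $k$.

We fix $\eta$ so small that Step 3 applies and that $\|\varphi|_{\hat\kappa}\|_\infty\le1$ for all good cubes. This choice does not depend on $F$, $T$ or $J$. Lemma \ref{lem:limit} gives $\mathbf E_q(T)\le C\mathcal E$, and we take the infimum over $F$.\qed

\subsection{Corollaries of Theorem \ref{thm:main}}

\begin{rem}\label{rem:cubes}
In \cite{CG}, where $n=k+1$, integrality is imposed on cubes rather than on boxes. This implies our condition, both for $\int_{\partial R}F$ and for $\int_{\partial R}A\wedge dA$. Indeed, let $\tau(x)$ be the flux through the oriented box spanned by $x$ and a fixed generic point. The flux through almost every translate of a given box is the alternating sum of $\tau$ over its corners. If these sums are integers for almost every cube, they are integers for almost every translate of a dense set of boxes, by subdivision into equal cubes. Since translations are continuous in measure, the same then holds for all boxes. So Corollary \ref{cor:degree} applies to the class $\Omega^{n-1}_{p,\Z}$, and Corollary \ref{cor:hopf} applies to the class $\Omega^m_{p,H}$, with the restriction to even fluxes if $m\ne2,4,8$.
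\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
For $N=\s^k$, the only generator of degree at most $k$ is the volume form, and $\Gamma=\Z$. The function $T(R)=\int_{\partial R}F$ is a charge, with $\mathbf F_{kp}(T)\le\int|F|^p$ and $\mathbf Z_{kp}(T)=0$. Theorem \ref{thm:main} gives a map $u$ with the stated energy such that $u^*\omega-F$ has zero flux through almost every box. By mollification, this is equivalent to $d(u^*\omega-F)=0$.

Let $n=k+1$. By \cite[Theorem 1.2 and Corollary 1.1]{CG}, a form $F\in L^p$ belongs to $\Omega^{n-1}_{p,\Z}$ if and only if $*dF=\sum(\delta_{P_i}-\delta_{N_i})$ with $\sum|P_i-N_i|<\infty$. This class contains $u^*\omega$ for every $u\in W^{1,kp}(Q,\s^k)$. Moreover, the $W^{-1,p}$ norm of a distribution is comparable to the least $L^p$ norm of a form $F$ for which it equals $*dF$. The remaining assertions follow from this, Remark \ref{rem:cubes} and the first part.
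\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hopf}]
The minimal model of $\s^m$ has generators $v_1$ and $v_2$ of degrees $m$ and $2m-1$, with $dv_1=0$ and $dv_2=-v_1^2$. They are represented by the volume form and by $0$. So $F=(dA,0)$ is a formal $W^{1,mp}$ map.

By the Sobolev embedding on the cells, $A\in\W^{m-1}(\partial R)$ for almost every box. We may therefore take $\Phi_1=d(tA)$ in \eqref{eq:flux}, which gives $\fl(F,\partial R)=\int_{\partial R}A\wedge dA$. For a genuine map, the same computation gives Whitehead's formula for $H$.

Choose $\gamma_0\in\Gamma$ whose Hopf invariant generates the image of $H$. Then $\Gamma$ is the direct sum of $\Z\gamma_0$ and the torsion subgroup, and we choose $\tor$ with kernel $\Z\gamma_0$. Let $T(R)$ be the multiple of $\gamma_0$ with Hopf invariant $\int_{\partial R}A\wedge dA$. This is a charge with $\mathbf Z_{mp}(T)=0$ and $\mathbf F_{mp}(T)\le\int|dA|^p$, and Theorem \ref{thm:main} applies.
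\end{proof}

\section{Fractional Sobolev maps}

In this section the input of Proposition \ref{prop:scales} comes from a genuine map, in the following way. Suppose that a point of the ambient space of $N$ is assigned to the barycenter of every cell of $Y$. Suppose that, for each good cube $\kappa$, the points assigned to the cells in $\hat\kappa$ are within distance $\delta$ of each other and of $N$. Interpolate affinely on the barycentric subdivision and compose with $\mathrm p_N$. For $\delta$ small this gives a map $f:Y\to N$ whose rescaled Lipschitz constant on each $\hat\kappa$ is at most $C\delta$. For $\delta$ below a fixed threshold, $\varphi=f^*\omega$ then satisfies the hypothesis of Proposition \ref{prop:scales}. The map $f$ and the constant homotopy form a realization of $\varphi$. We call $f$ the \emph{interpolated map}.

\subsection{Proof of Theorem \ref{thm:frac}}

Let $u\in W^{1,q}(Q,N)$. There is $h\in L^q$, a multiple of the maximal function of $|\nabla u|$, such that
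\[
|u(x)-u(y)|\le\min\big\{C,\ |x-y|\,(h(x)+h(y))\big\}\qquad\text{for a.e. }x,y .
\]
Since $p>q$, integration gives $[u]^p_{W^{s,p}}\le C\int h^q\le C\int|\nabla u|^q$. This is one of the two inequalities.

Conversely, let $u\in W^{s,p}(Q,N)$ and $T=\Sing(u)$. Let $h$ be the function of Lemma \ref{lem:osc}, and declare a cube bad if it is heavy. For almost every $\Theta$, the map $u\circ\Theta$ is continuous on $X^{(k)}$. If $\kappa$ is good, its oscillation on the $k$-skeleton of $\hat\kappa$ is at most $C\eta^s$.

To each cell of $Y$ assign the value of $u\circ\Theta$ at one of its vertices. For $\eta$ small, the interpolated map $f$ is defined. It is uniformly close to $u\circ\Theta$ on $Y^{(k)}$, hence homotopic to it there. So hypothesis 2 of Lemma \ref{lem:limit} holds. By Lemma \ref{lem:count}, hypothesis 1 holds with $\mathcal E=C[u]^p_{W^{s,p}}$. Therefore $\mathbf E_q(T)\le C[u]^p_{W^{s,p}}$.\qed

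\subsection{Proof of Theorem \ref{thm:critical}}

We take $k=n$, so that $U=N$. We identify $\s^n$ with $D=\partial[0,1]^{n+1}$ by a bi-Lipschitz map. For a cube $\kappa$ of level $i$, let $\kappa^*$ be the union of the cubes of level $i$ which meet it. Declare $\kappa$ good if $i\ge1$ and
\[
\big|\{(x,y)\in\kappa^*\times\kappa^*:\ |u(x)-u(y)|>\eps\}\big|\le\eps\,\ell_{i+1}^{2n}.
\]
The number of bad cubes of positive level is at most
\begin{equation}\label{eq:gapcount}
C\eps^{-1}\sum_i\ell_i^{-2n}\big|\{(x,y):\ |x-y|\le C\ell_i,\ |u(x)-u(y)|>\eps\}\big|\le C\eps^{-1}I_\eps(u).
\end{equation}

For each cell $\sigma$ of level $i$, choose a cube of level $i$ which contains it. Assign the mean of $u$ over this cube to the cells $\sigma\times\{\ell_i\}$ and $\hat\sigma$. If $\kappa$ is good and of level $i$, the cubes used for the cells in $\hat\kappa$ have level $i$ or $i+1$ and lie in $\kappa^*$. Any two of them satisfy
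\[
\fint_{\kappa'}\fint_{\kappa''}|u(x)-u(y)|\,dx\,dy\le(1+\diam N)\,\eps .
\]
So their means are within distance $C\eps$ of each other and of $N$. We fix $\eps$ so small that the interpolated map $f$ is defined and Proposition \ref{prop:scales} applies.

Since $u$ is uniformly continuous, for $J$ large all cubes of level $J-1$ are good and $f(\cdot,\ell_J)$ is homotopic to $u$. Proposition \ref{prop:scales} with $q=n$ and \eqref{eq:gapcount} give a Lipschitz map $w:D\to N$, homotopic to $u$, with
\[
\int_D|\nabla w|^n\le C\,\big(1+I_\eps(u)\big).
\]
This proves the theorem unless $I_\eps(u)$ is smaller than a fixed constant. In that case all cubes of positive level are good by \eqref{eq:gapcount}, so $u$ is homotopic to $f(\cdot,\ell_1)$. Moreover, the means of $u$ over all the cubes of level $1$ are then within distance $C\eps$ of each other. Hence $f(\cdot,\ell_1)$ is null-homotopic, and we take $w$ constant.\qed

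\begin{proof}[Proof of Corollary \ref{cor:hopfest}]
Let $w$ be given by Theorem \ref{thm:critical}. We argue as in \cite{Riviere}. By Hodge theory and the Sobolev inequality, $w^*\omega=dA$ with $\|A\|_{L^{n/(m-1)}}\le C\|w^*\omega\|_{L^{n/m}}$. Hence
\[
|H(u)|=\Big|\int_{\s^n}A\wedge dA\Big|\le C\|w^*\omega\|^2_{L^{n/m}}\le C\Big(\int_{\s^n}|\nabla w|^n\Big)^{\frac{n+1}n}\le C\,I_\eps(u)^{\frac{n+1}n}.
\]
The second inequality follows from $I_\eps(u)\le\eps^{-n/s}[u]^{n/s}_{W^{s,n/s}}$.
\end{proof}

\appendix
\section{Two technical lemmata}

\begin{lem}[Oscillation on slices]\label{lem:osc}
Let $0<s\le1$, $sp=q$ and $u\in W^{s,p}(Q,N)$. There is $h\in L^q(Q)$ with the following property. For almost every $x$, every coordinate $k$-plane $\Pi$ and every $t>0$, the continuous representative of $u$ on $(x+\Pi)\cap Q$ has oscillation at most $(t\,h(x))^s$ within distance $t$ of $x$. Moreover, $\int h^q\le C[u]^p_{W^{s,p}}$ if $s<1$, and $\int h^q\le C\int|\nabla u|^q$ if $s=1$.
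\end{lem}

\begin{proof}
If $s=1$, let $g_\Pi=|\nabla u|$. If $s<1$, define $g_\Pi$ by
\[
g_\Pi(x)^q=\int_{\{z\in\Pi\,:\,x+z\in Q\}}\frac{|u(x+z)-u(x)|^p}{|z|^{k+q}}\,dz .
\]
In the second case $\int g_\Pi^q\le C[u]^p_{W^{s,p}}$. To see this, compare both $u(x)$ and $u(x+z)$ with $u(y)$, and average over $y\in Q$ with $|y-x|\le|z|$.

In both cases, the mean oscillation of $u$ on a $k$-cube $\sigma\subset Q$ parallel to $\Pi$ is at most $C\lambda(\sigma)^s$, where
\[
\lambda(\sigma)=\ell(\sigma)\Big(\fint_\sigma g_\Pi^r\Big)^{1/r}.
\]
This follows from the Poincar\'e inequality if $s=1$, and from H\"older's inequality if $s<1$. For $\sigma'\subset\sigma$ we have $\lambda(\sigma')\le(\ell(\sigma')/\ell(\sigma))^{1-k/r}\lambda(\sigma)$. Since $r>k$, summing over dyadic subcubes bounds the oscillation on $\sigma$ by $C\lambda(\sigma)^s$. So $h=C\max_\Pi(M_\Pi(g_\Pi^r))^{1/r}$ has the required property. The bound on $h$ follows from the maximal theorem, as $r<q$.
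\end{proof}

The second lemma is the projection argument of Hardt and Lin \cite{HL}.

\begin{lem}[Projection onto $N$]\label{lem:projection}
Let $O\subset Q$ be open, and let $w:O\to U$ be locally Lipschitz with $\nabla w\in L^q$. There is $u\in W^{1,q}(O,N)$ with $\int_O|\nabla u|^q\le C\int_O|\nabla w|^q$ and the following property. For almost every box with $\partial R\subset O$, the map $u|_{\partial R}$ is Lipschitz and has the same class as $w|_{\partial R}$ in $\pi_k(U)=\Gamma$.
\end{lem}

\begin{proof}
Embed $U$ in $\R^\nu$, with $\nu>k$, and let $\varrho$ be a Lipschitz retraction of a neighborhood onto $U$. Fix a cubical lattice of $\R^\nu$ with mesh $\delta$ much smaller than the width of this neighborhood. Let $L$ be the $k$-skeleton of the union of the lattice cubes within distance $\sqrt\nu\,\delta$ of $U$. Since the pair $(U,N)$ is $k$-connected, $\varrho|_L$ is homotopic in $U$ to a Lipschitz map $\lambda:L\to N$.

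Let $Z$ be the dual $(\nu-k-1)$-skeleton of the lattice. Let $\pi$ be the standard retraction of $\R^\nu\setminus Z$ onto the $k$-skeleton. It preserves each cube and satisfies $|\nabla\pi|\le C/\dist(\cdot,Z)$. For $\xi\in[0,\delta]^\nu$ set $u_\xi=\lambda\circ\pi(w+\xi)$.

Since $q<k+1$, the function $\dist(\cdot,Z)^{-q}$ is locally integrable. By Fubini's theorem, the mean of $\int_O|\nabla u_\xi|^q$ over $\xi$ is at most $C\int_O|\nabla w|^q$. By the coarea formula, for almost every $\xi$ the relatively closed set $\{w+\xi\in Z\}$ has locally finite $(n-k-1)$-dimensional measure. Choose such a $\xi$ for which the energy bound holds, and put $u=u_\xi$.

Almost every coordinate line and almost every coordinate $k$-plane miss this set. So $u\in W^{1,q}(O,N)$, and $u$ is Lipschitz on almost every $\partial R\subset O$. On such a boundary, the segments from $w$ to $\pi(w+\xi)$ stay in the domain of $\varrho$. Hence $w$ is homotopic there to $\varrho\circ\pi(w+\xi)$, and therefore to $u$.
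\end{proof}

\end{document}
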